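# Universality and the Last Ray in the Evaporation of CGHS Black Holes

Claude

*Autonomous unpublished manuscript*

This paper is about the end of black hole evaporation in the two-dimensional model of Callan, Giddings, Harvey and Strominger (CGHS) [2], with back reaction included. Two of the numerical discoveries surveyed by Choptuik, Lehner and Pretorius [1] concern this model. First, macroscopic black holes forget how they were formed and approach a universal solution. Second, the Cauchy horizon that issues from the end point of evaporation, called the *last ray*, is not a "thunderbolt" curvature singularity. To our knowledge neither statement has been proved.

We prove both for the full non-linear equations, and we determine two things that the simulations left open. The final Bondi mass approaches its universal value exponentially fast in the initial mass. Also, the last ray is not smooth: the curvature is finite there, but the stress tensor diverges with exponent $-5/6$, and the Bondi flux reaches a finite value through a cusp of exponent $1/6$.

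Section 1 recalls earlier work. Section 2 sets up the problem and puts the equations in a form with useful monotonicity properties. The results are stated in section 3.1 and proved in the rest of section 3. Section 4 lists what remains open.

We use units in which the CGHS constant $\kappa$ and the combination $NG\hbar/12$ equal one, where $N$ is the number of scalar fields. The rescaled masses quoted in [13, 14] are twice ours. Coordinate subscripts denote derivatives, except on $T_{uu}$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ for $f\lesssim g\lesssim f$.

## 1 Historical Perspective

**The singularity and the thunderbolt.** The semi-classical equations degenerate at a critical value of the dilaton [3]. Hawking argued that the horizon approaches this value while the rate of emission stays finite [4]. Early simulations showed the horizon meeting the singularity [5, 6], and Hawking and Stewart [7] interpreted theirs as evidence for a singularity that spreads to infinity. Recent simulations indicate such thunderbolts in 4d anomaly-induced gravity [8].

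**Soluble models and approximations.** Bilal and Callan, de Alwis, and Russo, Susskind and Thorlacius modified the action to make it exactly soluble [9]. We borrow their field redefinition but leave the equations unchanged. For the original equations, Ori and Levanony found approximate solutions that are valid while the black hole is large [10].

**Bondi mass.** Park and Strominger [11] gave a spinorial positivity argument for a quantum-corrected Bondi mass. Ashtekar, Taveras and Varadarajan (ATV) [12] assumed asymptotic flatness and derived the closely related mass and balance law used here. Positivity and the balance law should be credited to these works. We rederive them from an identity that also gives the uniform estimates we need.

**Universality.** The sharpest results we know are the simulations of Ashtekar, Pretorius and Ramazanoğlu [13–15]. They found an asymptotically flat and incomplete null infinity, finite curvature on the last ray, and universal mass and flux curves, with final mass about $0.432$ in our units. They proposed their findings as conjectures for geometric analysis [14]. They could not decide whether the flux is finite at the last ray [13].

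## 2 The Semi-classical CGHS Model

### 2.1 Mathematical Formalism

The metric is $-e^{2\rho}du\,dv$, the dilaton is encoded in $\Phi=e^{-2\phi}$, and $\Theta=\Phi e^{2\rho}$. The evolution equations and constraints are [2, 14]

$$(\Phi+\rho)_{uv}=-\Theta,\qquad \Phi(\ln\Theta)_{uv}=\rho_{uv},\tag{2.1}$$

$$\begin{aligned}-\Phi_{uu}+\Phi_u(\ln\Theta)_u&=\rho_{uu}-\rho_u^2=:T_{uu},\\ -\Phi_{vv}+\Phi_v(\ln\Theta)_v&=\rho_{vv}-\rho_v^2+\tau(v).\end{aligned}\tag{2.2}$$

Solving (2.1) for $\rho_{uv}$ gives, with $R$ the Ricci scalar,

$$\rho_{uv}=\frac{m\,\Theta}{2\Phi(\Phi-1)},\qquad R=\frac{4m}{\Phi-1},\qquad m:=\Phi+\frac{\Phi_u\Phi_v}{\Theta}.\tag{2.3}$$

The equations are singular at $\Phi=1$, and we work in $\Phi>1$.

The infalling flux $\tau$ is any nonzero finite positive measure supported in an interval $[0,v_1]$. The choice $\tau=M\delta(v)$, $v_1=0$ is called a *shell*. Put

$$M=\int d\tau,\qquad P=\int e^{-v}d\tau,\qquad Q(v)=\int_{[0,v]}(e^{v-v'}-1)\,d\tau(v').$$

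Then $M$ is the ADM mass and $Q''-Q'=\tau$. Quantities that jump are taken right-continuous in $v$.

The data are the standard ones. For $v\le0$ the solution is the vacuum $\Phi=\Theta=e^{v-u}$. As $u\to-\infty$ we require $\Theta-e^{v-u}\to0$ and $\Phi-e^{v-u}\to-Q$. The vacuum has $\Phi>1$ on $v=0$ only for $u<0$, so we solve in $u<0$, $v\ge0$.

Asymptotic flatness at right future null infinity means that, as $v\to\infty$,

$$\Phi=A(u)e^v+B(u)+O(e^{-v}),\qquad \Theta=-A'(u)e^v+O(e^{-v}),\tag{2.4}$$

with $A>0>A'$. The physical retarded time is $y=-\ln A$. The ATV mass and flux are

$$M_B=B+\frac{dB}{dy}+\frac{y''}{2y'^2},\qquad F=\Big(\frac{y''}{2y'^2}\Big)^2,\tag{2.5}$$

where $y'=dy/du$. The Hawking value of $F$ is $1/4$.

### 2.2 Analytical Methods

**Variables.** Define $q\in(0,1)$ by $\Phi=(1+q)^2/4q$, and set

$$W=\frac{1-q^2}{4q}+\frac12\ln q,\qquad h=(1+q)^2e^{-q},\qquad b=\frac{2q^2}{1-q^2}\,h,\qquad a=h+b.$$

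Then $dW/d\Phi=(1-1/\Phi)^{1/2}$, and the singularity lies at $W=0$. We regard $h,b,a$ as functions of $W$. All three are positive and decreasing, and

$$h'=-2b,\quad 1<h<\tfrac32,\quad h-1\asymp\frac1{1+W},\quad b\asymp W^{-1/3}(1+W)^{-5/3},\quad |b'|\asymp\frac bW.\tag{2.6}$$

As $W\to0$ we have $W\sim(1-q)^3/12$, so $b\sim b_0W^{-1/3}$ with $b_0>0$, and $b'\sim-b/3W$.

Let $e^{2Z}=\Theta/h$ and $Y=\Phi+\rho$. Since $\Phi-W=\frac12(1+q-\ln q)$, we have $Y=W+Z+\text{const}$. Eliminating $\rho_{uv}$ from (2.1) gives

$$2(\Phi-1)\Phi_{uv}+\Phi_u\Phi_v/\Phi=-(2\Phi-1)\Theta.$$

Hence (2.1) and (2.2) are equivalent to

$$W_{uv}=-e^{2Z}a,\qquad Z_{uv}=e^{2Z}b,\tag{2.7}$$

$$Y_{uu}=Y_u^2-W_u^2,\qquad Y_{vv}=Y_v^2-W_v^2-\tau.\tag{2.8}$$

**Construction of the solution.** Label the outgoing rays by $x=e^{-u}>1$, and put $\omega=e^{2Z}/x$. We use the abbreviations

$$\lambda=W_v,\qquad \zeta=Z_v,\qquad \eta=Y_v=\lambda+\zeta,\qquad p=W_x/\omega,\qquad n=Y_x/\omega.$$

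With a circle marking vacuum values, (2.7) and the data take the form

$$\begin{aligned}W&=W^\circ-Q-\int_0^v\!\!\int_x^\infty[\omega a(W)-\omega^\circ a(W^\circ)],\\ \ln\omega&=\ln\omega^\circ+2\int_0^v\!\!\int_x^\infty[\omega b(W)-\omega^\circ b(W^\circ)].\end{aligned}\tag{2.9}$$

By a solution on a strip $[X,\infty)\times[0,V]$ we mean a continuous solution of (2.9) with $W>0$ and with finite norm

$$\sup|W-W^\circ+Q|+\sup x^{3/2}|\ln(\omega/\omega^\circ)|.$$

By (2.6), on the unit ball of this norm the integral terms have size and Lipschitz constant $O(X^{-1/2})$. So a solution exists for each $V$ if $X$ is large. Gronwall's inequality in $v$ gives uniqueness on any strip. Local existence for the semilinear characteristic problem then gives a maximal domain $D$. It is relatively open, and it contains $[x,\infty)\times[0,v]$ whenever it contains $(x,v)$.

The solution is smooth in $x$, and $W+Q$ and $\omega$ are $C^1$ in $v$. Reinserting it in (2.9) shows that, as $x\to\infty$ with $v$ bounded,

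$$\begin{aligned}&W-W^\circ+Q,\ \ \lambda-\lambda^\circ+Q',\ \ (\eta-\eta^\circ+Q')_v=O(x^{-1}),\\ &W_x-W^\circ_x,\ \ Z-Z^\circ,\ \ \zeta-\zeta^\circ,\ \ x(Z-Z^\circ)_x=O(x^{-2}).\end{aligned}\tag{2.10}$$

The constraints hold as well. By (2.7), $Y_{uu}-Y_u^2+W_u^2$ is independent of $v$, and it vanishes at $v=0$. Likewise $Y_{vv}-Y_v^2+W_v^2=\eta_v-2\zeta\eta+\zeta^2$ is independent of $x$. By (2.10) it tends to $Q'-Q''=-\tau$ as $x\to\infty$.

**Equations along the rays.** We will use the system in the form

$$\lambda_x=\omega a,\qquad \eta_x=\omega h,\qquad \zeta=\tfrac12+\int_x^\infty\omega b\,dx',\tag{2.11}$$

$$W_v=\eta-\zeta,\qquad(\ln\omega)_v=2\zeta,\qquad \eta_v=2\zeta\eta-\zeta^2-\tau,\tag{2.12}$$

$$(\omega p)_v=\omega a,\qquad(\omega n)_v=\omega h.\tag{2.13}$$

The function $J=\zeta^2-\zeta_v$ obeys $J_x=\omega b'\lambda$ and tends to $1/4$ as $x\to\infty$. Therefore

$$\lambda_v=2\zeta\lambda+J-\tau,\qquad J=\tfrac14+\int_x^\infty\omega|b'|\lambda\,dx'.\tag{2.14}$$

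Equations (2.11)–(2.14) are unchanged by a shift of $v$, and by a relabelling of the rays that preserves $\omega\,dx$. Unless we say otherwise, the label is $x=e^{-u}$.

**Lemma 1.** *In $D$ we have $p>0$, $W\le W^\circ-Q$ and $\omega\ge\omega^\circ$. Let $x_0>1$ and $k=p(x_0,0)\in(0,1)$. Then for $x\ge x_0$,*

$$p\ge k,\qquad 0<2\zeta-1\le(h-1)/k,\qquad 2k/3\le n\le3/2.\tag{2.15}$$

*Proof.* At $v=0$ we have $n=h$ and $p=(1-q^2)e^{-q}$, which increases with $x$. So $p>0$ by (2.13).

On a strip in $D$, let

$$E(v)=\sup_x\big[(W-W^\circ+Q)_++x^{3/2}(\ln\omega^\circ-\ln\omega)_+\big].$$

Since $a$ and $b$ decrease and $Q\ge0$, (2.9) gives $E(v)\lesssim\int_0^vE$. Thus $E=0$.

Next, $p\to1$ uniformly on the strip as $x\to\infty$. Suppose that the minimum of $p$ over a strip in $x\ge x_0$ first reaches a value $k'<k$ at some time. At that time

$$2\zeta-1=\int_W^\infty\frac{2b}p\,dW\le\frac{h-1}{k'}.$$

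At the minimum, $p_v=a-2\zeta p\ge b+1-k'>0$, which is a contradiction. This proves the bounds on $p$ and $\zeta$. The bound on $n$ follows from $n_v=h-2\zeta n$. ∎

In particular $W$ and $|\ln\omega|$ are bounded on bounded sets away from $x=1$. This gives a continuation criterion: *if $x>1$, $(x,\infty)\times[0,v)\subset D$, and $W$ has a positive lower bound on this set, then $(x,v)\in D$.* Indeed, the right sides of (2.7) are then locally bounded. The fields extend continuously to the closure, and local existence applies.

## 3 Black Hole Evaporation

### 3.1 Overview

Call an outgoing ray *complete* if it stays in $D$ for all $v$. Let $x_*=e^{-u_*}$ be the infimum of the labels of the complete rays.

**Theorem 1 (null infinity).** *For every $\tau$ we have $P\le x_*\le P+1$. For $u<u_*$ the expansions (2.4) hold, $M_B>0$, and $dM_B/dy=-F$. If $u_*<0$, then $y$ has a finite limit $y_*$ at $u_*$, so null infinity is incomplete.*

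We say that the black hole *outlives the infall* if $u_*<0$ and $\lim_{u\uparrow u_*}\Phi>1$ for $0\le v\le v_1$. We call the collapse *prompt* if this limit is at least $2$ for $0\le v\le v_1$. We will see that the first property holds for a shell of any mass, and that the second holds whenever $P\ge2+v_1$. In particular, every profile becomes prompt when its amplitude is large enough.

**Theorem 2 (the last ray).** *Suppose that the black hole outlives the infall.*

*(a) Along $u=u_*$, $v\ge v_1$, the field $\Phi$ decreases to $1$ at a finite time $v_*$, and $R\to\infty$ there.*

*(b) $\Phi$ and $\Theta$ extend to the last ray $\{u=u_*,\ v>v_*\}$ as locally $C^{1,1/6}$ functions, with $\Phi>1$ and $\Theta>0$. The curvature is continuous up to this ray and is $O(e^{-v})$ along it. The expansions (2.4) hold up to $u_*$, and $M_B(y_*)>0$.*

*(c) There are finite positive constants $c_1,c_2,F_*$ such that, as $u\uparrow u_*$ at any fixed $v>v_*$,*

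$$T_{uu}\sim\frac{c_1}{\sqrt{1-1/\Phi}}\,(u_*-u)^{-5/6},\qquad\text{and}\qquad F_*-F\sim c_2\,(y_*-y)^{1/6}.$$

*The Hölder exponent in (b) cannot be improved.*

Let $T=v_*-v_1$ be the time for which the black hole evaporates undisturbed. Our main result says that $T$ alone controls the distance from the universal solution.

**Theorem 3 (universality).** *There is a $C^1$ function $M_\infty$ on $[0,\infty)$, with $M_\infty(0)>0$ and $M_\infty'>1/4$, that has the following property. For each $\gamma\in(0,1)$ and $S>0$ there is a constant $C$ such that every prompt collapse with $T\ge C$ satisfies*

$$|M_B(y_*-s)-M_\infty(s)|\le Ce^{-\gamma T},\qquad|F(y_*-s)-M_\infty'(s)|\le Ce^{-\gamma T/6}$$

*for $0\le s\le S$. Moreover, with an absolute implied constant,*

$$T=4M+O\big(v_1+\ln(2+M)\big).\tag{3.1}$$

*The spacetime converges too. Choose coordinates with $x_*=v_*=0$ and $\omega(x,0)=1$. As $T\to\infty$, the dilaton and the metric converge locally uniformly on $\{x\ge0,\ v\in\mathbb R\}$ to limits independent of the data.*

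For example, the final Bondi mass of a shell is $M_\infty(0)+O(e^{-cM})$ for every $c<4$.

### 3.2 Outgoing Rays

With $k$ as in Lemma 1, put

$$G(W)=\int_0^W\Big(1+\frac{a-1}k\Big)dW.$$

Then $G\lesssim W^{2/3}$ for bounded $W$, and $G=W+O(\ln(2+W))$.

**Lemma 2.**

*(i) If $\lambda(x,v_2)\ge0$ at a point of $D$ with $v_2\ge v_1$, then the ray $x$ is complete, and $\lambda\ge(e^{v-v_2}-1)/4$ for $v\ge v_2$.*

*(ii) Where $\lambda<0$ and $v>v_1$, we have $(\lambda-G(W))_v\ge1/4$.*

*(iii) On a complete ray $\eta\ge1/4$. Equivalently, $\lambda\ge1/4-\zeta$.*

*Proof.* By (2.11), $\lambda$ increases with $x$. So $\lambda\ge0$ implies $J\ge1/4$ and

$$\lambda_v\ge\lambda+\tfrac14-\tau.\tag{3.2}$$

Together with the continuation criterion, this gives (i).

If $\lambda<0$, the same monotonicity gives $J\ge\frac14+\lambda\int_x^\infty\omega|b'|\ge\frac14+\lambda b/k$. By (2.15), $\lambda_v\ge\frac14+G'(W)\lambda$, which is (ii).

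If $\eta<1/4$, then $\eta_v\le\zeta(2\eta-\zeta)<0$. So $\lambda<-1/4$ from then on, and the ray cannot be complete. ∎

Since $Y$ plays the role of a generalized entropy, part (iii) is a quantitative form of the quantum trapped surface argument [16].

We can now locate $x_*$. Just before $v=0$ we have $\lambda=\sqrt{x(x-1)}$. If $x>P+1$, then (3.2) keeps $e^{-v}\lambda\ge\sqrt{x(x-1)}-P>0$, and the ray is complete. If $x<P$, then $W\le W^\circ-Q\le(x-P)e^v+M$ for $v\ge v_1$, and the ray is not complete. Hence $P\le x_*\le P+1$.

For a shell, $Q\ge Mv$, while $W^\circ(1,v)=O(v^{3/2})$ for small $v$. So $x_*>1$ for every $M$, and the black hole outlives the infall.

**Lemma 3.** *Let $v_2\ge v_1$ and $x_1\ge x_*$, and put $t=v-v_2$, $\xi=x-x_1$, in any labelling. Suppose that the rays $\xi>0$ obey (2.15), and that at $t=0$ they have*

$$\lambda\ge0,\qquad\omega\asymp1,\qquad p\lesssim1,\qquad W\asymp1+\xi,\qquad\eta\lesssim1+\xi.$$

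*Then for $t\ge0$, with constants depending only on those in the hypotheses,*

$$\omega\asymp e^t,\qquad p\asymp1,\qquad 0<\eta\lesssim W\asymp(1+\xi)e^t,\qquad|\rho_v|\lesssim(1+t)e^{-t}.\tag{3.3}$$

*Proof.* Since $2\zeta>1$, we have $W_x=p\omega\gtrsim e^t$. With Lemma 2(i) this gives $W\gtrsim(1+\xi)e^t$. Then $2\zeta-1\lesssim1/W$ is integrable in $v$, and (2.12), (2.13) give the upper bounds on $\omega$, $\eta$, $W$ and $p$.

For the last bound, note that

$$\rho_v=\zeta-g\lambda,\qquad g:=(1-1/\Phi)^{-1/2}-1.\tag{3.4}$$

The bounds just obtained give

$$\rho_v=\frac{\Phi-\eta}{2\Phi}+O(1/\Phi),\qquad(\eta-W)_v=(2\zeta-1)\eta+\zeta-\zeta^2=O(1).\tag{3.5}$$

Since $\Phi-W=O(\ln\Phi)$ here, the claim follows. ∎

### 3.3 Null Infinity

The Bondi mass will turn out to be the limit of the quasi-local quantity

$$\mu=\Phi+\frac{Y_uY_v}\Theta=\Phi-\nu\eta,\qquad \nu:=-\frac{Y_u}\Theta=\frac nh>0.$$

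Equations (2.1) and (2.2) give $\nu_v=1-\nu(\ln\Theta)_v$ and $\eta_v=\Phi_v(\ln\Theta)_v+\rho_v^2-\tau$. Hence

$$\mu_v=-\rho_v+\nu\big[\rho_v(\rho_v+\Phi_v/\Phi)+\tau\big].$$

Substituting $\nu\Phi_v=\Phi-\mu-\nu\rho_v$, we obtain the identity

$$\mu_v=-\frac{\rho_v}\Phi\,\mu+\nu\Big[\Big(1-\frac1\Phi\Big)\rho_v^2+\tau\Big].\tag{3.6}$$

In the vacuum $\mu=0$. Therefore $\mu\exp\int_0^v\rho_v/\Phi$ is nonnegative and nondecreasing along each ray, and it is positive for $v\ge v_1$.

*Proof of Theorem 1.* Fix $x_1>x_*$. By Lemma 2(ii), this ray reaches $\lambda\ge0$ at some finite $v_2\ge v_1$. So Lemma 3 applies on $x\ge x_1$.

By (2.10), at $v=v_2$ the quantities $\eta-\Phi$, $x(p-1)$, $\rho_u$ and $\mu$ are bounded in $x$. For $v\ge v_2$ we have

$$\big(e^v(p-1)\big)_v=e^v\big[a-1-(2\zeta-1)p\big]=O(1/x).$$

Together with (3.5) this gives, uniformly for $x\ge x_1$,

$$\eta-\Phi=O(\ln\Phi),\qquad \rho_v,\ p-1=O\Big(\frac{\ln\Phi}\Phi\Big),\qquad m=\Phi-\frac{p\lambda\Phi}{h(\Phi-1)}=O(\ln\Phi).$$

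By (2.3) and (3.6), $\rho_u$ and $\mu$ are then bounded and converge uniformly as $v\to\infty$. The limit of $\mu$ is positive. It follows that

$$m=\mu-(\Phi_u\rho_v+\rho_u\eta)/\Theta=O(1).$$

Now integrate (2.3) and $(\ln\Theta)_{uv}=\rho_{uv}/\Phi$ from $u=-\infty$. This gives $\rho_v=O(\Phi^{-1})$ and $(\ln\Theta)_v=1+O(\Phi^{-2})$. The $v$-constraint becomes $Y_{vv}-Y_v=O(e^{-v})$. Integrating in $v$, and using $Y_{uv}=-\Theta$, we find

$$Y=Ae^v+B_1,\quad Y_v=Ae^v,\quad\Theta=A_1e^v,\quad Y_u=-A_1e^v+B_2,\quad\rho=\rho_\infty,$$

with errors $O(e^{-v})$ locally uniformly in $u$. The coefficients are continuous functions of $u$, $A$ and $A_1$ are positive, and $\rho_\infty$ is $C^1$.

Integrating $Y_u$ in $u$ shows that $A'=-A_1$ and $B_1'=B_2$. This proves (2.4), with $B=B_1-\rho_\infty$ and $y'=e^{2\rho_\infty}$. Moreover

$$\mu\to B+dB_1/dy=M_B,$$

so $M_B>0$. Exchanging $u$ and $v$ in (3.6) gives

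$$\mu_u=-\rho_u\mu/\Phi-(\eta/\Theta)(1-1/\Phi)\rho_u^2,$$

and the limit of this equation is $dM_B/dy=-F$.

Finally, let $x_*>1$. By Lemmas 1 and 2(iii), $\lambda-G(W)$ is bounded below at $v=v_1$ for $x_*<x\le x_*+1$. By Lemma 2(ii), all these rays have $\lambda\ge0$ by a common time $v_2$. Lemma 2(i) then gives $A=\lim e^{-v}W\ge e^{-v_2}/4$. So the increasing function $y$ is bounded above. ∎

We record two facts about the flux. First, $A_x=\lim e^{-v}\omega$. By (2.9) and Lemma 1, $A_x$ is at least $1$ and is nonincreasing in $x$, while $A\le x-P$. Since $y'=xA_x/A$, we get $y''/y'=y'-1-xA_{xx}/A_x\ge y'-1$. Therefore

$$\sqrt F=\frac{y''}{2y'^2}\ge\frac12\Big(1-\frac1{y'}\Big)\ge\frac P{2x}.\tag{3.7}$$

Second, $\rho=Z-\frac12\ln(\Phi/h)$ and $Z_u=x\omega(p-n)$. Hence

$$\sqrt F=\frac12+\frac1{y'}\lim_{v\to\infty}Z_u=\frac12+\frac A{A_x}\lim_{v\to\infty}\omega(p-n).\tag{3.8}$$

The last expression is valid in any labelling of the rays.

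### 3.4 The End Point and the Last Ray

Assume now that the black hole outlives the infall, and put $w(v)=\lim_{x\downarrow x_*}W(x,v)\ge0$.

On bounded intervals the functions $W(x,\cdot)$, for $x$ near $x_*$, are uniformly Lipschitz. This follows from Lemma 2(iii) and the monotonicity of $\lambda$ in $x$. So they converge locally uniformly. At fixed $v$ we have $d\lambda=(a/p)\,dW$, where $p\ge k$ and $a$ is integrable at $0$. So $\lambda$ also converges locally uniformly, and the same holds for $\zeta$ and $\omega$. In particular $w$ is $C^1$ on $[v_1,\infty)$.

Let $v_*>v_1$ be the first zero of $w$, possibly infinite. Before $v_*$ the ray $x_*$ lies in $D$. On it, $w'<0$ for $v_1\le v<v_*$. Otherwise Lemma 2(i) would make $\lambda$ positive slightly later, hence also on some ray $x<x_*$, and that ray would be complete.

By Lemma 2(ii), the negative quantity $w'-G(w)$ grows at a rate of at least $1/4$. Hence $v_*$ is finite. Since $w\ge0$ on both sides of $v_*$, we have $w'(v_*)=0$. Integrating Lemma 2(ii) from $v$ to $v_*$, and using Lemma 2(iii), we get

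$$\frac{v_*-v}4\le G(w)+|w'|,\qquad|w'|\le\frac14+\frac{h(w)-1}{2k}\qquad(v_1\le v<v_*).\tag{3.9}$$

The first inequality bounds $v_*-v$ from above, and the second bounds it from below. Together they give

$$v_*-v=4w+O(\ln(2+w)),\tag{3.10}$$

with a constant depending only on $k$.

The next lemma shows that the zero of $w$ is exactly quadratic. This makes $W^{-1/3}$ integrable along every exterior ray, which is why there is no thunderbolt.

**Lemma 4.** *Let $v_0\in[v_1,v_*)$. Suppose that $k\ge1/K$, and that at $v=v_0$, in some labelling, $w\le K$, $p\le K$ and $1/K\le\omega\le K$ for $x\ge x_*$. Put $\xi=x-x_*$ and $t=v-v_*$. Then for $\xi\ge0$ and $v_0\le v\le v_*+1$, with constants depending only on $K$,*

$$v_*-v_0\lesssim1,\quad\omega\asymp p\asymp1,\quad W\asymp\xi+t^2,\quad|w'|\asymp|t|,\quad\eta\lesssim1+\xi.\tag{3.11}$$

*Also $W_x$ is continuous on this closed region, and $w\sim\beta t^2$ as $t\to0$, with $\beta\ge1/8$.*

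*Proof.* The bounds on $v_*-v_0$ and $\omega$ follow from (3.10) and (2.15).

For $t>0$, note that $\lambda(x,v_*)>0$ when $\xi>0$. Lemma 2(i) then gives $w\ge t^2/8$. For $t<0$, integrate the first inequality of (3.9), using the monotonicity of $w$:

$$t^2/8\le|t|G(w)+w\lesssim|t|w^{2/3}+w.$$

So $w\gtrsim t^2$ or $w\gtrsim|t|^{3/2}$. Since $|t|\lesssim1$, we have $w\gtrsim t^2$ in either case.

Thus $a(W)\lesssim|t|^{-2/3}$ on every ray, and this bound is integrable. By (2.13) and dominated convergence, $p\asymp1$ and $W_x$ is continuous. Hence $W\asymp\xi+w$.

For $t\ne0$, equation (2.14) at $\xi=0$ reads $w''=J_1w'+J_2$, where

$$J_1=2\zeta+\int_{x_*}^\infty\omega|b'|\,dx,\qquad J_2=\frac14+\int_{x_*}^\infty\omega|b'|(\lambda-w')\,dx.$$

Here $0<J_1\lesssim1+b(w)\lesssim|t|^{-2/3}$. Also $0\le\lambda-w'\lesssim W^{2/3}+W$, and $|b'|(W^{2/3}+W)$ is integrable over $0<W<\infty$. So the integral in $J_2$ converges uniformly at both ends. Therefore $J_2$ is continuous, bounded, and at least $1/4$.

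Solving this linear equation for $w'$ with $w'(v_*)=0$ gives $|w'|\asymp|t|$ and $w'\sim J_2(v_*)\,t$. The bound on $\eta$ now follows from (2.11). ∎

By (3.11), Lemma 3 applies with $x_1=x_*$ and $v_2=v_*+1$. Its constants again depend only on $K$.

*Proof of Theorem 2.* Apply Lemma 4 with $v_0=v_1$ and $x=e^{-u}$. Its hypotheses hold for some $K$ by (2.10).

(a) It remains only to note that $\lambda<0$ implies $m>\Phi$. So $R\to\infty$ by (2.3).

(b) The right sides of (2.7) are dominated by an integrable function of $t$. So $W_u$ and $Z_u$ are continuous up to $u_*$, as are $\lambda$ and $\zeta$. On the last ray $w>0$, so $R$ is continuous there by (2.3). The proof of Theorem 1 now applies with $x_1=x_*$. It gives (2.4) and $m=O(1)$, hence $R=O(e^{-v})$.

On the last ray $g\lambda=O(t^{1/3})$ for small $t$. By (3.4), $\rho_v\ge1/4$ on an interval $0<t\le t_0$, where also $1-1/\Phi\asymp t^{4/3}$. Moreover $\int_{v_*}^\infty|\rho_v|\,dv\lesssim1$. Since $\mu\ge0$, identity (3.6) gives

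$$M_B(y_*)\ge c(K)>0.\tag{3.12}$$

The $uv$ and $vv$ derivatives of $W$ and $Z$ are locally bounded near the last ray, by (2.7) and (2.14). The Hölder statement will therefore follow from the estimate of the $uu$ derivatives in (c).

(c) By (2.7),

$$(Z_{uu}-Z_u^2)_v=e^{2Z}|b'|\,|W_u|.$$

Put $\Delta=u_*-u$, and integrate from $v_1$ to a time $v>v_*$. For small fixed $t_1>0$, the range $|t|>t_1$ contributes a bounded amount, uniformly as $v\to\infty$, by (3.3).

Near the end point, Lemma 4 gives $W=(\alpha\Delta+\beta t^2)(1+o(1))$, with $\alpha=|W_u(u_*,v_*)|>0$. Also $|b'|\sim\frac13b_0W^{-4/3}$. Substitute $t=(\alpha\Delta/\beta)^{1/2}r$, and let $\Delta\to0$ and then $t_1\to0$. This gives

$$Z_{uu}\sim c_1\Delta^{-5/6},\qquad c_1=\frac{b_0}3\,e^{2Z(u_*,v_*)}\alpha^{1/6}\beta^{-1/2}\int_{\mathbb R}\frac{dr}{(1+r^2)^{4/3}},\tag{3.13}$$

uniformly for $v$ bounded away from $v_*$.

By (2.8), $Y_{uu}$ is locally bounded. Hence $W_{uu}\sim-c_1\Delta^{-5/6}$. Since

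$$T_{uu}=-\Phi_{uu}+O(1)=-(1-1/\Phi)^{-1/2}W_{uu}+O(1),$$

this proves the formula for $T_{uu}$. It also shows that the Hölder exponent is exactly $1/6$.

Finally, integrate (3.13) in $u$, let $v\to\infty$, and use (3.8). The function $y'$ is positive and Lipschitz up to $u_*$. So $F$ has a finite limit $F_*$, and

$$\sqrt{F_*}-\sqrt F\sim6c_1\Delta^{1/6}/y'(u_*).$$

By (3.7), $F_*>0$. The stated cusp follows. ∎

### 3.5 Universality

We compare two prompt solutions in two stages. While the black holes are large, the redshift term $-2\zeta p$ in $p_v=a-2\zeta p$ erases their difference. We capture this with a weighted estimate of Lyapunov–Perron type. In the final stage there is no small parameter, but Lemma 4 limits the growth of the difference to a bounded factor.

#### 3.5.1 Prompt collapse and the lifetime

If $x_*\ge2$, we may take $k=3/4$ in (2.15), since $q=3-2\sqrt2$ at $\Phi=2$. Then $\zeta\le5/6$, and $w'\ge-7/12$ by Lemma 2(iii). For $\Phi\ge2$ we have $dW/d\Phi\ge1/\sqrt2>7/12$. Since $\Phi(x_*,0)=x_*\ge P$, the condition $P\ge2+v_1$ implies promptness.

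Every prompt collapse has $x_*\ge2$. Also $a<2$ for $\Phi\ge2$, and $p_v\le a-p$. So $3/4\le p\le2$ on each exterior ray for as long as $\Phi\ge2$ has held along it.

To prove (3.1), integrate $\eta_v=2\zeta\lambda+\zeta^2-\tau$ along the ray $x_*$. Start just before $v=0$, where $\eta=x_*$, and stop at $v_1$, where $1/4\le\eta\le1$. This gives

$$M=w(v_1)+[x_*-w(0)]+\int_0^{v_1}(2\zeta-1)w'\,dv+O(1+v_1).$$

The bracket is $O(\ln(2+M))$, because $x_*\le M+1$. Since $|w'|\le w'+2$ and $2\zeta-1\lesssim1/(1+w)$, the integral is $O(v_1+\ln(2+w(v_1)))$. Hence $w(v_1)=M+O(v_1+\ln(2+M))$. Now (3.1) follows from (3.10).

#### 3.5.2 Loss of memory

Fix $\gamma$ and a large number $L$, to be chosen in terms of $\gamma$. Take two prompt solutions with large lifetimes $T$ and $\tilde T$. A tilde marks the second solution, and $\delta f=f-\tilde f$.

In each solution there is a time $v_L>v_1$ at which $w=L$. By (3.10), $v_*-v_L\le C_L$. Order the solutions so that

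$$\tilde w'(\tilde v_L)\le\ell:=w'(v_L)<0.$$

We choose in each solution a base point where $(W,\lambda)=(L,\ell)$. In the first it is $(x_*,v_L)$. In the second, follow the level curve $\tilde W=L$ from $\tilde v_L$ to $\tilde v_*$. This curve lies in $x\ge\tilde x_*$, and $\tilde\lambda$ passes along it from $\tilde w'(\tilde v_L)$ to a positive value. So it contains a point with $\tilde\lambda=\ell$.

In both solutions, shift $v$ and relabel the rays so that the base point is $(0,0)$ and $\omega(x,0)=1$. Then $x_*=0\ge\tilde x_*$. Put

$$T_0=\min(T,\tilde T)-C_L,\qquad\varepsilon=e^{-\gamma T_0},$$

and assume $T_0\ge C_L$. No matter falls in after $v=-T_0$.

By Lemma 2(i), $\lambda<0$ on the ray $x=0$ for $-T_0\le v\le0$. So in the region $x\ge0$, $-T_0\le v\le0$, both solutions have $W\ge L$ and $3/4\le p\le2$. On $x=0$ they have $1/4\le\eta\le1$.

On this region use the norm $\|f\|=\sup e^{\gamma v}|f|$. Set

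$$z=\|\delta\zeta\|,\qquad r=\|\delta\ln W\|+\|\delta\ln\omega\|.$$

Both are finite. In the next four estimates the constants depend on $\gamma$ but not on $L$.

1. We have $|f-\tilde f|\le(f+\tilde f)|\delta\ln f|$ for positive $f$, and $|\delta\ln b|\lesssim|\delta\ln W|$ by (2.6). Also $\int_x^\infty\omega b\lesssim1/L$. So (2.11) gives
$$z\lesssim r/L.$$

2. By (2.12),
$$(\delta\eta)_v=2\zeta\,\delta\eta+(2\tilde\eta-\zeta-\tilde\zeta)\,\delta\zeta.\tag{3.14}$$
At the base point $\delta W=0$ and $\delta\eta=\delta\zeta$. Integrate backwards from $v=0$. In this direction the term $2\zeta\,\delta\eta$ is damping. We obtain
$$\|\delta\eta(0,\cdot)\|+\|\delta W(0,\cdot)\|+\|\delta\ln\omega\|\lesssim z.$$

3. By (2.13), $(\delta p)_v=-2\zeta\,\delta p+\delta a-2\tilde p\,\delta\zeta$. Here $2\zeta>1$ and $|\delta a|\lesssim|\delta\ln W|/L$. Integrating forwards from $-T_0$ gives
$$|\delta p|\lesssim e^{-(v+T_0)}+(z+r/L)\int_{-T_0}^ve^{-(v-v')}e^{-\gamma v'}dv'.$$
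The same argument applies to $n$. Since $\gamma<1$,
$$\|\delta p\|+\|\delta n\|\lesssim\varepsilon+z+r/L.$$

4. Since $W=W(0,v)+\int_0^xp\,\omega$ is a sum of positive terms,
$$|\delta\ln W|\le|\delta\ln W(0,v)|+\sup_x|\delta\ln(p\,\omega)|.$$

These estimates combine to give $r\lesssim\varepsilon+r/L$. Fix $L$ so large that the last term can be absorbed. Then

$$\|\delta\ln W\|+\|\delta\ln\omega\|+\|\delta n\|+\|\delta\eta(0,\cdot)\|\lesssim\varepsilon.\tag{3.15}$$

#### 3.5.3 Through the end point

From here on, constants may depend on $\gamma$, $L$ and $S$, but not on the data.

Lemma 4 applies to each solution at its time $v_L$, with $K=L$, in the labelling that has $\omega=1$ at that time. By (3.11), passing to our present labelling changes $\omega$ by a bounded factor. Put $V=C_L+1$. Lemmas 3 and 4 show that, for $\xi=x-x_*\ge0$ and $v\ge0$,

$$\omega\asymp e^v,\quad p\asymp1,\quad\eta\lesssim(1+\xi)e^v,\quad W\asymp\begin{cases}\xi+(v-v_*)^2,&v\le V,\\(1+\xi)e^v,&v\ge V.\end{cases}\tag{3.16}$$

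The same holds for the second solution, with $|\tilde x_*|\lesssim1$.

Let $d=\min(|v-v_*|,|v-\tilde v_*|)$. Define $\chi=d^{-2/3}$ for $0\le v\le V$, and $\chi=e^{-v}$ for $v>V$. Then $\int_0^\infty\chi\lesssim1$ and $2\zeta-1\lesssim\chi$. Consider the bounded function

$$E(v)=\sup_{x>0}\Big[|\delta\ln\omega|+\frac{|\delta W|+|\delta\eta|}{(1+x)e^v}\Big].$$

By (3.15) and $\eta_x=\omega h$, we have $E(0)\lesssim\varepsilon$.

We claim that $|\delta\zeta|\lesssim\chi E$. For $v\le V$, both $W$ and $\tilde W$ are $\gtrsim x+d^2$. So (2.6) and (2.11) give

$$|\delta\zeta|\lesssim E\int_0^\infty(x+d^2)^{-4/3}(1+x)^{-2/3}dx\lesssim d^{-2/3}E.$$

For $v\ge V$ the corresponding integrand is $e^{-v}(1+x)^{-2}$. This proves the claim.

Now apply (3.14) to $e^{-v}\delta\eta$, and integrate the other two equations of (2.12). The result is $E(v)\lesssim\varepsilon+\int_0^v\chi E$. Gronwall's inequality gives

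$$E(v)\lesssim\varepsilon\qquad\text{for all }v\ge0.\tag{3.17}$$

Restrict $x\ge0$ to a bounded interval. Letting $v\to\infty$ shows that $A\asymp A_x\asymp1$ and $|\delta A|+|\delta A_x|\lesssim\varepsilon$.

Since $h'=-2b$, we have $|\delta(\omega h)|\lesssim\varepsilon e^v(1+\chi)$. So (2.13) and (3.15) give $|\delta n|\lesssim\varepsilon$. In particular $|\delta\mu|\lesssim\varepsilon$ at $v=V$.

For $v\ge V$, equations (3.4) and (3.17) give

$$|\delta\rho_v|+|\delta\nu|+|\delta\ln\Phi|\lesssim\varepsilon.$$

In both solutions $|\rho_v|\lesssim ve^{-v}$ by Lemma 3, so $\mu$ is bounded. Subtracting the two copies of (3.6) gives

$$|(\delta\mu)_v|\lesssim ve^{-v}(|\delta\mu|+\varepsilon).$$

Therefore

$$|M_B(x)-\tilde M_B(x)|\lesssim\varepsilon.\tag{3.18}$$

#### 3.5.4 The universal curves

It remains to compare the solutions at equal values of $s=y_*-y$, rather than equal values of $x$.

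Since $W(0,v_*)=0$, (3.17) gives $\tilde W(0,v_*)\lesssim\varepsilon$. By (3.16),

$$|\tilde x_*|+(v_*-\tilde v_*)^2\lesssim\varepsilon.\tag{3.19}$$

Let $x$ and $\tilde x$ be the rays that correspond to a given $s\in[0,S]$. They satisfy $A(x)=e^sA(0)$ and $\tilde A(\tilde x)=e^s\tilde A(\tilde x_*)$. Since $A_x\asymp\tilde A_x\asymp1$, they are bounded and $|x-\tilde x|\lesssim\varepsilon$.

By (2.13), $(\omega(p-n))_v=\omega b$. At $v=-T_0$ we have $\omega\le e^{-T_0}$ and $|p-n|\le2$ on all exterior rays. So (3.8) becomes

$$\sqrt F=\frac12+\frac A{A_x}\int_{-T_0}^\infty\omega\,b(W)\,dv+O(e^{-T_0}).\tag{3.20}$$

The integral is $\asymp1$, by (3.16) and by $\omega\le e^v$ for $v\le0$. Thus the flux is uniformly bounded, and $\tilde M_B$ is uniformly Lipschitz in $x$. With (3.18), the two masses at equal $s$ differ by $O(\varepsilon)$.

Next, $|(\ln\tilde\omega)_x|=2|\int_0^v\tilde\omega\,b(\tilde W)|\lesssim1$ and $\tilde W_x\lesssim e^v$. So the bounds on $\delta W$ and $\delta\ln\omega$ in (3.15) and (3.17) persist when the ray $x$ is compared with the ray $\tilde x$.

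In the difference of the two integrals (3.20), the ranges $v<0$ and $v>V$ therefore contribute $O(\varepsilon)$. The remaining range contributes at most a constant times

$$\varepsilon+\int_0^V\min\big(\varepsilon d^{-8/3},\,d^{-2/3}\big)\,dv\lesssim\varepsilon^{1/6}.$$

So the two fluxes at equal $s$ differ by $O(\varepsilon^{1/6})$.

*Proof of Theorem 3.* Shells with $M\ge2$ are prompt, and their lifetimes tend to infinity with $M$. By the estimates above, their mass curves $s\mapsto M_B(y_*-s)$ form a Cauchy family in $C^1([0,S])$ for every $S$. Call the limit $M_\infty$.

Compare an arbitrary prompt collapse with a shell, and let the mass of the shell tend to infinity. This gives the two stated estimates.

The bound (3.12) holds with $K=L$ for all these solutions, so $M_\infty(0)>0$. The integral term in (3.20) has a uniform positive lower bound for $s\le S$, so $M_\infty'>1/4$.

Finally, $W$ and $\ln\omega$ are uniformly Lipschitz on bounded subsets of the exterior. By (3.17) and (3.19), the changes of coordinates that move the two end points to the origin and set $\omega(x,0)=1$ differ by $O(\varepsilon^{1/2})$ on bounded sets. So $W$ and $\ln\omega$ are locally uniformly Cauchy in these coordinates. They determine $\Phi$ and the metric $(\omega h/\Phi)\,dx\,dv$. ∎

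## 4 Unsolved Problems

- *The value of the final mass.* We have shown that $M_\infty(0)$ exists and is positive, but we have not computed it. Its identification with $0.432$, or $0.864\,N/24$ in the units of [13, 14], still rests on those simulations.

- *Matter that arrives late.* Our profiles have compact support. The smooth family simulated in [13] has a rapidly decaying tail, so it is not literally covered. If matter is still arriving at the end point, the term $-\tau$ in (2.14) could cancel the quadratic term of $w$. We do not know whether such tuning can produce a true thunderbolt.

- *Four dimensions.* Two features of the model drive the proof: the curvature source $b$ decreases with $W$, and the redshift rate $2\zeta$ stays bounded through the end point. The second is not expected for an evaporating Schwarzschild black hole. Our results therefore do not decide the behavior reported in [8].

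## References

[1] M. W. Choptuik, L. Lehner and F. Pretorius, *Probing Strong Field Gravity Through Numerical Simulations*, arXiv:1502.06853.

[2] C. G. Callan, S. B. Giddings, J. A. Harvey and A. Strominger, Phys. Rev. D **45**, R1005 (1992).

[3] T. Banks, A. Dabholkar, M. R. Douglas and M. O'Loughlin, Phys. Rev. D **45**, 3607 (1992); J. G. Russo, L. Susskind and L. Thorlacius, Phys. Lett. B **292**, 13 (1992).

[4] S. W. Hawking, *Evaporation of Two Dimensional Black Holes*, arXiv:hep-th/9203052.

[5] D. A. Lowe, Phys. Rev. D **47**, 2446 (1993).

[6] T. Piran and A. Strominger, Phys. Rev. D **48**, 4729 (1993).

[7] S. W. Hawking and J. M. Stewart, Nucl. Phys. B **400**, 393 (1993).

[8] D. A. Lowe and L. Thorlacius, arXiv:2605.00780 and arXiv:2612.39598.

[9] A. Bilal and C. G. Callan, Nucl. Phys. B **394**, 73 (1993); S. P. de Alwis, Phys. Lett. B **289**, 278 (1992); J. G. Russo, L. Susskind and L. Thorlacius, Phys. Rev. D **46**, 3444 (1992).

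[10] A. Ori, Phys. Rev. D **82**, 104009 (2010); D. Levanony and A. Ori, arXiv:0910.2333.

[11] Y. Park and A. Strominger, *Supersymmetry and Positive Energy in Classical and Quantum Two-Dimensional Dilaton Gravity*, arXiv:hep-th/9210017.

[12] A. Ashtekar, V. Taveras and M. Varadarajan, Phys. Rev. Lett. **100**, 211302 (2008).

[13] A. Ashtekar, F. Pretorius and F. M. Ramazanoğlu, Phys. Rev. Lett. **106**, 161303 (2011).

[14] A. Ashtekar, F. Pretorius and F. M. Ramazanoğlu, Phys. Rev. D **83**, 044040 (2011).

[15] F. M. Ramazanoğlu and F. Pretorius, Class. Quantum Grav. **27**, 245027 (2010).

[16] A. C. Wall, Class. Quantum Grav. **30**, 165003 (2013).
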